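\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vG}{\varGamma}
\newcommand{\vL}{\varLambda}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Cc}{C_{\mathsf{c}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\exend}{\hfill $\Diamond$}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
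\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[Doubly sparse measures on non-commutative groups]
{Doubly sparse measures on non-commutative groups:\\[2mm]
 Weyl's law characterises lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A cocompact lattice in a locally compact group has finite density,
  and its spectrum obeys Weyl's law. We prove a converse on every
  second countable unimodular group, amenable or not. If an ergodic
  random point measure with complex weights has finite density, and
  its diffraction satisfies an upper bound of Weyl type, it is a finite
  sum of Dirac combs on cosets of lattices, weighted by matrix
  coefficients of finite-dimensional unitary representations. No
  separation, local complexity or approximate group structure is
  assumed. For Lie groups, this is a spectral characterisation of
  finite unions of cosets of cocompact lattices, and it forces
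  arithmeticity for simple groups of higher rank. We also extend the
  theorem of Lev and Olevskii on positive definite measures with
  discrete spectrum from Euclidean space to all second countable
  unimodular groups.
\end{abstract}

\maketitle

\section{Introduction}

A cocompact lattice $\vG$ in a locally compact group $G$ is small in
two senses at once. It is a discrete subset of $G$, and the
representation $\pi$ of $G$ on $L^2(G/\vG)$ is a discrete sum of
irreducible ones \cite{GGPS}. The second property has a quantitative
form in terms of the Hilbert--Schmidt norm,
\begin{equation}\label{eq:trace}
   \|\pi(u)\|_{\HS}^2 \,=\, \vol(G/\vG)\,\|u\|_2^2 ,
\end{equation}
valid for all continuous $u$ with sufficiently small support. For
$G=\RR^d$, this is an instance of Poisson summation, and expresses that
the dual lattice has density $\vol(G/\vG)$. In general, it is the
simplest case of Selberg's trace formula, and it lies behind Weyl's
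law. Whether anything other than lattices can be small in both senses
is a basic question in the theory of aperiodic order.

In Euclidean space, the question goes back to Meyer \cite{Mey},
C\'ordoba \cite{Cor} and Lagarias \cite{Lag}. Lev and Olevskii
\cite{LO1} proved that a measure with uniformly discrete support and
spectrum lives on finitely many cosets of a lattice, provided that
$d=1$ or that the measure is positive. For positive definite measures,
a locally finite spectrum is enough \cite{LO2}. Favorov \cite{Fav}
showed that signed measures can involve several incommensurate
lattices. Kurasov and Sarnak \cite{KS} found aperiodic Delone sets with
a locally finite spectrum, so some bound on the growth of the spectrum
is needed in general. Such sets have recently been classified
\cite{AK,Wei}.

Baake, Strungaru and Terauds \cite{BST} moved the problem to locally
compact Abelian groups, and called a measure \emph{doubly sparse} when
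its support and that of its Fourier transform have finite density.
They obtained the lattice structure for measures supported in a Meyer
set. For positive definite, doubly sparse measures with uniformly
discrete support, they obtained an approximation by measures on
finitely many cosets of a lattice.

Meanwhile, aperiodic order has been developed on non-commutative
groups, with approximate lattices, model sets and their diffraction
\cite{BH,BHP,BHK}. As far as we know, no counterpart of the above
rigidity theorems is available there. The closest result is Adve's
converse theorem for $\mathrm{PSL}_2(\RR)$ \cite{Adve}, which recovers
a lattice from a discrete spectrum together with a multiplication law
for the eigenfunctions. Diffraction sees pair correlations only, and
provides no such law. The Abelian proofs do not carry over either.
They use the dual group, Bohr almost periodicity, and averages over
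balls or van Hove sets, and a group such as $\mathrm{SL}_n(\RR)$ offers
none of these.

Here, we solve the problem for stationary measures on all second
countable unimodular groups. The diffraction of a stationary random
measure is a unitary representation $\pi$, and we call it sparse when
\eqref{eq:trace} holds as an upper bound, up to a constant, along some
sequence of test functions with shrinking supports. Our main result,
Theorem~\ref{thm:main}, says that an ergodic random measure with sparse
support $\vL$ and sparse diffraction is almost surely a finite sum of
measures of the form
\begin{equation}\label{eq:comb}
   \sum_{t\in\vG} \langle \tau(t)\xi,\eta\rangle\,\delta_{gt} .
\end{equation}
Here, $\vG$ is a lattice, $g\in G$, and $\xi,\eta$ are vectors in a
finite-dimensional unitary representation $\tau$ of $\vG$. We call
\eqref{eq:comb} a \emph{comb of type} $(\vG,\tau)$. For Abelian $G$,
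its weight is a trigonometric polynomial. The number of types needed is
at most $\dens(\vL)\dens(\pi)$, and $\pi$ embeds into the sum of the
corresponding induced representations. So, a sparse spectrum of a
sparse measure always consists of automorphic representations. On a Lie
group of dimension $n$, an ergodic point process consists of finitely
many cosets of cocompact lattices precisely when its diffraction has
$O(T^n)$ Laplace eigenvalues below $T^2$; see Theorem~\ref{thm:Lie}.

Our second result, Theorem~\ref{thm:posdef}, is deterministic and needs
no growth condition. A positive definite measure whose support is
uniformly discrete, in a two-sided sense, and whose spectrum is
discrete is a finite sum of combs over a single cocompact lattice. This
extends \cite[Thm.~2.1]{LO2}, and replaces the approximation in
\cite[Sec.~5]{BST} by an exact description.

The main step is to convert the Weyl bound into an uncertainty
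principle on an infinite measure space, on which $G$ acts as an
abstract group. This is done by a non-commutative variant of Wiener's
lemma on the atoms of a measure. The translation argument of Amrein and
Berthier \cite{AB} then produces a discrete subgroup, and a second use
of the Weyl bound shows that its covolume is finite. The relevance of
uncertainty principles of this kind was noticed in \cite{BST}, where
they are applied on the internal space of a cut and project scheme. The
importance of exact coincidences between a point set and its translates
is a theme of \cite{LO1}.

Section~\ref{sec:prelim} sets up the measure space. In
Section~\ref{sec:sparse}, we define sparse representations and prove
the uncertainty principle. The structure theorem follows in
Section~\ref{sec:main}, and positive definite measures are treated in
Section~\ref{sec:posdef}. We close with Lie groups in
Section~\ref{sec:Lie}.

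\section{Notation and preliminaries}\label{sec:prelim}

Throughout, $G$ is a second countable, locally compact, unimodular
group with identity $e$ and a fixed Haar measure. A \emph{lattice} is a
discrete subgroup of finite covolume, not necessarily cocompact. Only
unimodular groups can contain one. Inner products are linear in the
first argument. For $f\in\Cc(G)$, we put
$f^*(g)=\overline{f(g^{-1})}$ and write $f_y(g)=f(gy^{-1})$ for the
right translates. Then,
\begin{equation}\label{eq:conv}
  (h^**f)(\lambda)=\int_G \overline{h(g)}\,f(g\lambda)\dd g
  \quad\text{and}\quad
  \bigl((h_x)^**f_y\bigr)(\lambda)=(h^**f)(x\lambda y^{-1}).
\end{equation}
Let $\cP$ be the set of non-negative functions in $\Cc(G)$ with
integral $1$. The following form of the Alaoglu--Birkhoff theorem is
our substitute for van Hove averages.

\begin{fact}\label{fact:mean}
  Let\/ $\Phi$ be a linear map from\/ $\Cc(G)$ to a Hilbert space that
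  intertwines left translation with a unitary representation. For\/
  $f\in\cP$, the projection of\/ $\Phi f$ to the invariant vectors lies
  in the closure of\/ $\Phi(\cP)$.
\end{fact}

\begin{proof}
  The closed convex hull of the orbit of $\Phi f$ has a unique element
  of least norm. This element is invariant, and it has the same
  projection as $\Phi f$.
\end{proof}

By taking direct sums, one sequence in $\cP$ serves for finitely many
such maps at once.

\subsection{Random measures and diffraction}

Let $X$ be a standard Borel $G$-space with an ergodic invariant
probability measure $m$, and let $w\colon X\to\CC$ be a Borel function.
We consider
\[
   \mu_x \,=\, \sum_{g\in G} w(g^{-1}x)\,\delta_g ,
\]
so that $\mu_{gx}$ is the left translate of $\mu_x$ by $g$. We always
assume that the sets $\vL_x=\{g: w(g^{-1}x)\ne0\}$ are locally finite
and almost surely non-empty, and that
$\int_X |\mu_x|(K)^2\dd m(x)<\infty$ for all compact $K\subseteq G$. We
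then call $\mu$ an \emph{ergodic random measure}. The usual stationary
ergodic random measures with these properties are all of this form,
with $X$ a space of measures and $w(x)=x(\{e\})$. This includes the
hull of a Delone set with bounded weights, equipped with an ergodic
invariant measure.

The support of $\mu$ is \emph{sparse} if the number $\dens(\vL)$ in
\[
   \int_X \card(\vL_x\cap K)\dd m(x) \,=\, \dens(\vL)\vol(K)
\]
is finite. We assume this from now on. It is automatic for a
\emph{point process}, meaning that $w$ takes only the values $0$ and
$1$.

Let $\rho$ be the representation on $L^2(m)$ given by
$\rho(g)F(x)=F(g^{-1}x)$. The functions $x\mapsto\mu_x(f)$ with
$f\in\Cc(G)$ form an invariant subspace, whose closure we call $\cH$.
The restriction $\pi$ of $\rho$ to $\cH$ is the \emph{diffraction} of
$\mu$. It is determined by the autocorrelation; compare
\cite[Sec.~2]{BH2}. If $G$ is Abelian, $\pi$ acts by characters on the
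$L^2$-space of the usual diffraction measure.

\subsection{The transverse measure}

We need the Palm measure of $\mu$, extended to all translates of the
cross section $Y=\{w\ne0\}$; see \cite{BHK} for background. For a Borel
set $E\subseteq X$, put
\[
   \vL_x(E) \,=\, \{g\in G : g^{-1}x\in E\}.
\]
Then $\vL_x(Y)=\vL_x$ and $\vL_x(hE)=\vL_x(E)h^{-1}$. If $E$ is covered
by countably many translates of $Y$, the measure
$B\mapsto\int_X\card(\vL_x(E)\cap B)\dd m(x)$ is a countable sum of
left-invariant Radon measures. So, it equals $\sigma(E)\vol$ for some
$\sigma(E)\in[0,\infty]$. For all other Borel sets, put
$\sigma(E)=\infty$. This defines a measure $\sigma$ on $X$, in general
not $\sigma$-finite, with $\sigma(Y)=\dens(\vL)$. It is $G$-invariant,
because $G$ is unimodular.

A monotone class argument gives Campbell's formula,
\begin{equation}\label{eq:Campbell}
   \int_X\sum_{g\in G}\Phi(g,g^{-1}x)\dd m(x)
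   \,=\, \int_G\int_E\Phi(g,y)\dd\sigma(y)\dd g ,
\end{equation}
for Borel functions $\Phi\geqslant0$ that vanish off $G\times E$, where
$E$ has $\sigma$-finite measure. In particular, $\vL_x(E)$ is almost
surely empty if $\sigma(E)=0$, and almost surely locally finite if
$\sigma(E)<\infty$.

The group $G$ acts unitarily on $L^2(\sigma)$ by $(gv)(y)=v(g^{-1}y)$.
This action is not continuous in general. For $v\in L^2(\sigma)$, set
\[
   S_vf(x) \,=\, \sum_{g\in G}f(g)\,v(g^{-1}x),
\]
and call $v$ \emph{admissible} if $S_{|v|}f\in L^2(m)$ for all
$f\in\cP$. The admissible functions form a $G$-invariant vector space,
which contains $w$ and lies in $L^1(\sigma)$ by \eqref{eq:Campbell}.
For admissible $v$, the map $S_v$ intertwines left translation with
$\rho$, and
\begin{equation}\label{eq:rules}
   \rho(h)S_vf=S_v(h*f), \qquad S_{gv}f=S_v(f_g)
   \qquad\text{for } f,h\in\Cc(G),\ g\in G .
\end{equation}

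\begin{lemma}\label{lem:basic}
  The following properties hold.
\begin{enumerate}
\item For admissible\/ $v,v'$, there is a Radon measure\/
  $\gamma_{v,v'}$ on\/ $G$, positive if\/ $v,v'\geqslant0$, such that\/
  $\gamma_{v,v'}(\{\lambda\})=\langle\lambda v,v'\rangle$ and
\[
   \langle S_{gv}f,S_{hv'}f\rangle
   =\int_G (f^**f)(h\lambda g^{-1})\dd\gamma_{v,v'}(\lambda)
   \qquad\text{for } f\in\Cc(G),\ g,h\in G .
\]
\item If\/ $\sigma(E)<\infty$, then\/ $E$ is, up to a null set, an
  increasing union of sets\/ $E_k$ whose indicator functions are
  admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
  Put $\gamma_{v,v'}(\psi)=\int_X\sum_\lambda\psi(\lambda)\,
  v(\lambda^{-1}y)\,\overline{v'(y)}\dd\sigma(y)$. Expanding the two
  sums and applying \eqref{eq:Campbell} to the second gives
  $\langle S_vf,S_{v'}f'\rangle=\gamma_{v,v'}\bigl((f')^**f\bigr)$.
  With $|v|$, $|v'|$ and $f,f'\geqslant 0$, this shows that
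  $\gamma_{v,v'}$ is a Radon measure and justifies the general case.
  Now (1) follows from \eqref{eq:conv} and \eqref{eq:rules}.

  For (2), fix a compact neighbourhood $C$ of $e$, and let $E_k$ be the
  set of $y\in E$ with $\card(\vL_y(E)\cap C^{-1}C)\leqslant k$. The
  points $x$ for which $\vL_x(E)$ is not locally finite form an
  invariant $m$-null set, which meets $E$ in a $\sigma$-null set. So,
  the $E_k$ exhaust $E$. Each left translate of $C$ contains at most
  $k$ points of $\vL_x(E_k)$, whence $S_{1_{E_k}}f$ is bounded.
\end{proof}

Let $q\geqslant0$ be admissible. Keeping only the atoms of
$\gamma_{q,q}$, we get
\begin{equation}\label{eq:atoms}
   \sum_{\lambda\in G}(f^**f)(\lambda)\,\langle\lambda q,q\rangle
   \,\leqslant\, \|S_qf\|^2 \qquad\text{for } f\in\cP .
\end{equation}
By ergodicity, the projection of $S_qf$ to the invariant vectors is the
constant $\int q\dd\sigma$. Hence, by Fact~\ref{fact:mean}, the
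right-hand side of \eqref{eq:atoms} tends to
$\bigl(\int q\dd\sigma\bigr)^2$ along a suitable sequence in $\cP$.

\section{Sparse representations}\label{sec:sparse}

\subsection{Definition and examples}

We take \eqref{eq:trace} as the model for a notion of density.

\begin{definition}
  The \emph{density} of a continuous unitary representation $\pi$ of
  $G$ is
\[
   \dens(\pi) \,=\, \sup_U\;\inf_{\varphi}\;
   \frac{\|\pi(\varphi*\varphi)\|_{\HS}^2}{\|\varphi*\varphi\|_2^2},
\]
  where $U$ runs through the neighbourhoods of $e$, and $\varphi$
  through the non-zero functions in $\Cc(G)$ with $\varphi=\varphi^*$
  and $\supp(\varphi)\subseteq U$. We call $\pi$ \emph{sparse} if
  $\dens(\pi)<\infty$, and \emph{discrete} if $\pi(f)$ is compact for
  all $f\in\Cc(G)$. An ergodic random measure is \emph{doubly sparse}
  if its support and its diffraction are both sparse.
\end{definition}

This is a lower density, so sparseness only needs to be checked along
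one sequence of test functions.

\begin{example}\label{ex:induced}
  Let $\vG$ be a cocompact lattice with a finite-dimensional unitary
  representation $\tau$. The induced representation
  $\pi=\Ind_\vG^G\tau$ acts by left translation on the functions $s$
  with $s(gt)=\tau(t)^{-1}s(g)$ that are square integrable on $G/\vG$.
  The operator $\pi(u)$ has the continuous kernel
  $\sum_{t\in\vG}u(gth^{-1})\,\tau(t)$, so $\pi$ is discrete. If $u$ is
  supported close to $e$, at most one term of the sum is non-zero, and
\[
   \|\pi(u)\|_{\HS}^2 \,=\, \dim(\tau)\vol(G/\vG)\,\|u\|_2^2 .
\]
  Thus, finite sums of such representations, and their
  subrepresentations, are discrete and sparse. \exend
\end{example}

\begin{example}
  If $G$ is totally disconnected, we can take $\varphi=1_K$ for a
  compact open subgroup $K$. So, $\pi$ is sparse if its space of
  $K$-fixed vectors has dimension $O(1/\vol(K))$ along some sequence of
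  such subgroups that shrinks to $e$. If $G=\RR^d$, the sum of the
  characters in a set $S$ is sparse when $S$ has $O(T^d)$ points of
  norm at most $T$. This is a special case of Lemma~\ref{lem:Weyl}
  below. \exend
\end{example}

\subsection{An uncertainty principle}

Until the end of the proof of Theorem~\ref{thm:main}, let $\mu$ be
doubly sparse, and put $D=\dens(\pi)$. Let $V\subseteq L^2(\sigma)$ be
the closed linear span of the translates $gw$ with $g\in G$. The
orthogonal projection $P$ to $V$ commutes with $G$. We first show that
a function which correlates with $V$ has to overlap exactly with many
of its own translates.

\begin{lemma}\label{lem:Wiener}
  For admissible\/ $v_1,\dots,v_r$ and all\/ $f\in\cP$, one has
\[
   \Bigl(\sum_{i=1}^r\|Pv_i\|^2\Bigr)^{2} \,\leqslant\,
   D\sum_{\lambda\in G}(f^**f)(\lambda)
   \sum_{i,j=1}^r|\langle\lambda v_i,v_j\rangle|^2 .
\]
\end{lemma}

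\begin{proof}
  Choose $\varphi_n=\varphi_n^*$, with supports shrinking to $e$, such
  that $u_n=\varphi_n*\varphi_n$ satisfies $\|u_n\|_2=1$ and
  $\|\pi(u_n)\|_{\HS}^2\to D$. On $L^2(m)$, consider the operators
\[
   R_n=P_\cH\,\rho(u_n) \quad\text{and}\quad
   A_n=\sum_{i=1}^r\int_G f(g)\,
   \langle\,\cdot\,,S_{gv_i}\varphi_n\rangle\,S_{gv_i}\varphi_n\dd g ,
\]
  where $P_\cH$ is the projection to $\cH$. The integrands are
  continuous in trace norm by \eqref{eq:rules}. We have
  $\|R_n\|_{\HS}^2\to D$, and we shall pass to the limit in
\begin{equation}\label{eq:CS}
   |\tr(R_nA_n)|^2 \,\leqslant\, \|R_n\|_{\HS}^2\,\|A_n\|_{\HS}^2 .
\end{equation}

  The functions $u_n^**u_n$ are bounded by $1$, equal $1$ at $e$, and
  have shrinking supports. So, Lemma~\ref{lem:basic} gives
  $\|S_vu_n\|^2\to\gamma_{v,v}(\{e\})=\|v\|^2$ for every admissible
  $v$. If $v'$ is a finite linear combination of translates of $w$,
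  then $S_{v'}u_n\in\cH$ by \eqref{eq:rules}. Therefore,
\begin{equation}\label{eq:dist}
   \limsup_{n\to\infty}\|(1-P_\cH)S_vu_n\|
   \,\leqslant\, \lim_{n\to\infty}\|S_{v-v'}u_n\| \,=\, \|v-v'\| .
\end{equation}
  Letting $v'$ tend to $Pv$, we get
  $\liminf_n\|P_\cH S_vu_n\|^2\geqslant\|Pv\|^2$. The operator
  $\rho(\varphi_n)$ is self-adjoint and commutes with $P_\cH$, so
  $\langle R_nS_v\varphi_n,S_v\varphi_n\rangle=\|P_\cH S_vu_n\|^2$. We
  use this with $v=gv_i$, and Fatou's lemma yields
\[
   \liminf_{n\to\infty}\,\tr(R_nA_n)
   \,\geqslant\, \sum_{i=1}^r\|Pv_i\|^2 .
\]

  Next, with $\gamma_{ij}=\gamma_{v_i,v_j}$, Lemma~\ref{lem:basic}
  gives
\begin{align*}
   \|A_n\|_{\HS}^2
   &=\sum_{i,j}\iint f(g)f(h)\,
     |\langle S_{gv_i}\varphi_n,S_{hv_j}\varphi_n\rangle|^2\dd g\dd h\\
   &=\sum_{i,j}\iint J_n(\lambda,\lambda')
     \dd\gamma_{ij}(\lambda)\dd\overline{\gamma_{ij}}(\lambda'),
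\end{align*}
  where
\[
   J_n(\lambda,\lambda')=\iint f(g)f(h)\,u_n(h\lambda g^{-1})\,
   \overline{u_n(h\lambda' g^{-1})}\dd g\dd h .
\]
  The $J_n$ vanish off a fixed compact set, and the Cauchy--Schwarz
  inequality in $g$ gives $|J_n|\leqslant\|f\|_\infty$. If
  $J_n(\lambda,\lambda')\ne0$, then
  $h\lambda(\lambda')^{-1}h^{-1}\in\supp(u_n)\supp(u_n)^{-1}$ for some
  $h$ in the compact set $\supp(f)$. For $\lambda\ne\lambda'$, this
  fails when $n$ is large. On the diagonal, we have
  $J_n(\lambda,\lambda)\to\int f(h\lambda)f(h)\dd h=(f^**f)(\lambda)$,
  because $|u_n|^2$ is an approximate identity. By dominated
  convergence,
\[
   \lim_{n\to\infty}\|A_n\|_{\HS}^2
   \,=\, \sum_{\lambda\in G}(f^**f)(\lambda)
   \sum_{i,j}|\gamma_{ij}(\{\lambda\})|^2 .
\]
  The claim now follows from \eqref{eq:CS}.
\end{proof}

Let $V_E$ be the space of functions in $V$ that vanish off $E$. We also
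use $1_E$ for the operator of multiplication by the indicator function.

\begin{prop}\label{prop:UP}
  If\/ $\sigma(E)<\infty$, then\/
  $\|1_EP\,1_E\|_{\HS}^2\leqslant D\,\sigma(E)$. In particular, $1_EP$
  is compact, and\/ $\dim(V_E)\leqslant D\,\sigma(E)$.
\end{prop}

\begin{proof}
  Let $v_1,\dots,v_r$ be bounded functions that vanish off one of the
  sets $E_k$ from Lemma~\ref{lem:basic}. Let $T$ be the operator with
  kernel $\kappa(y,z)=\sum_iv_i(y)\overline{v_i(z)}$, and put
  $q(y)=\|\kappa(y,\cdot)\|$. Then $q$ is bounded and vanishes off
  $E_k$, so it is admissible, and $\|q\|=\|T\|_{\HS}$. The
  Cauchy--Schwarz inequality in $z$ gives
\[
   \sum_{i,j}|\langle\lambda v_i,v_j\rangle|^2
   =\iint\kappa(\lambda^{-1}y,\lambda^{-1}z)\,
   \overline{\kappa(y,z)}\dd\sigma(y)\dd\sigma(z)
   \,\leqslant\, \langle\lambda q,q\rangle .
\]
  By Lemma~\ref{lem:Wiener} and \eqref{eq:atoms}, we get
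  $(\tr PT)^2\leqslant D\,\|S_qf\|^2$ for all $f\in\cP$. Thus,
\[
   (\tr PT)^2 \,\leqslant\, D\Bigl(\int_E q\dd\sigma\Bigr)^{2}
   \,\leqslant\, D\,\sigma(E)\,\|T\|_{\HS}^2 .
\]
  By approximating the $v_i$, the outer inequality extends to all
  positive operators $T$ of finite rank on $L^2(E,\sigma)$.

  Put $B=1_EP\,1_E$, and take $T=\Pi B\Pi$, where $\Pi$ is a projection
  of finite rank in $L^2(E,\sigma)$. Then $\tr PT=\|T\|_{\HS}^2$, so
  $\|\Pi B\Pi\|_{\HS}^2\leqslant D\,\sigma(E)$. As $\Pi$ is arbitrary,
  the same bound holds for $B$. The remaining claims follow because
  $B=(1_EP)(1_EP)^*$, and because $B$ is the identity on $V_E$.
\end{proof}

\section{Measures with sparse support and sparse diffraction}
\label{sec:main}

Call $0\ne v\in V$ \emph{indecomposable} if $V$ contains no function of
the form $1_Fv$ other than $0$ and $v$. Non-zero functions with
disjoint supports are linearly independent. So, by
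Proposition~\ref{prop:UP}, repeated splitting of $w$ terminates, and
gives a partition $Y=Y_1\cup\dots\cup Y_N$ such that
\begin{equation}\label{eq:split}
   \text{each } 1_{Y_j}w \text{ is indecomposable, and }
   N\leqslant\dim(V_Y)\leqslant D\,\sigma(Y).
\end{equation}
Fix $j$, and put $E=Y_j$ and $v=1_Ew$, which is admissible. For
$\varepsilon>0$, consider the almost periods
\[
   G_\varepsilon \,=\, \{g\in G:\|gv-v\|<\varepsilon\} .
\]
The next proof follows the idea of \cite{AB}.

\begin{lemma}\label{lem:AB}
  There is a space\/ $W\subseteq V$, containing\/ $v$ and spanned by
  finitely many of its translates, whose stabiliser\/
  $\vG=\{g\in G: gW=W\}$ contains\/ $G_\varepsilon$ for some\/
  $\varepsilon>0$. The group\/ $\vG$ is discrete.
\end{lemma}

\begin{proof}
  We have $\|gv-v\|^2\geqslant\int_{E\setminus gE}|v|^2\dd\sigma$.
  Since $v$ has no zero on $E$ and $\sigma(E)<\infty$, it follows that
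  $\sigma(gE\setminus E)=\sigma(E\setminus gE)$ tends to $0$ with
  $\varepsilon$, uniformly for $g\in G_\varepsilon$.

  Let $W_\varepsilon$ be the span of $G_\varepsilon v$. If all these
  spaces had infinite dimension, we could choose $g_1,g_2,\dots$ such
  that $\sigma(g_nE\setminus E)<2^{-n}$ and the $g_nv$ are linearly
  independent. Then $E'=\bigcup_ng_nE$ has finite measure, while
  $V_{E'}$ has infinite dimension. This contradicts
  Proposition~\ref{prop:UP}. So, the nested spaces $W_\varepsilon$ are
  equal to one finite-dimensional space $W$ for all small
  $\varepsilon$. As
  $G_\varepsilon G_\varepsilon\subseteq G_{2\varepsilon}$, we get
  $G_\varepsilon\subseteq\vG$ for small $\varepsilon$.

  Let $E_0$ be the set where some member of a basis of $W$ is non-zero.
  Then $0<\sigma(E_0)<\infty$, and $tE_0=E_0$ up to null sets for all
  $t\in\vG$. Let $\vG'$ be a countable subgroup of $\vG$. With positive
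  probability, the set $\vL_x(E_0)$ is non-empty, locally finite and
  invariant under right multiplication by $\vG'$. Hence $\vG'$ is
  discrete. Since $G$ is metrisable, $\vG$ is discrete as well.
\end{proof}

Up to now, $\vG$ might be trivial. Indecomposability is what ties it to
the overlaps found in Lemma~\ref{lem:Wiener}.

\begin{lemma}\label{lem:proper}
  For each\/ $\delta>0$, the set\/
  $\{g\in G:|\langle gv,v\rangle|\geqslant\delta\}$ is contained in
  finitely many left cosets of\/ $\vG$.
\end{lemma}

\begin{proof}
  Otherwise, it contains elements $g_n$ from distinct cosets. After
  passing to a subsequence, $g_nv$ converges weakly to some $v'\in V$,
  and $v'\ne0$. We claim that $\|v'\|=\|v\|$. The convergence is then
  in norm, so $g_k^{-1}g_n\in G_\varepsilon\subseteq\vG$ for large $k$
  and $n$, which is a contradiction.

  Let $E'\subseteq\{v'\ne0\}$ have finite measure. As $1_{E'}P$ is
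  compact, $1_{E'}g_nv\to1_{E'}v'$ in norm. This implies
  $\sigma(E'\setminus g_nE)\to0$, so $\sigma(E')\leqslant\sigma(E)$.
  The set $\{v'\ne0\}$ has $\sigma$-finite measure, hence finite
  measure, and we may take it as $E'$. With $z_n=g_n^{-1}v'\in V$ and
  $F_n=g_n^{-1}E'$, we obtain
\[
   \|z_n-1_{F_n}v\| \,=\, \|v'-1_{E'}g_nv\| \,\longrightarrow\, 0 .
\]
  In particular, $\|z_n-1_Ez_n\|\to0$. Since $1_EP$ is compact, a
  subsequence of the $z_n$ converges in norm to some $z\in V$, with
  $\|z\|=\|v'\|>0$. As a limit of the functions $1_{F_n}v$, it has the
  form $1_Fv$. Thus $z=v$, because $v$ is indecomposable. This proves
  the claim.
\end{proof}

The space $G/\vG$ carries an invariant measure. We write
$Qf(g\vG)=\sum_{t\in\vG}f(gt)$ for the periodisation of $f\in\Cc(G)$.
For $s\in G$, unfolding gives
\begin{equation}\label{eq:unfold}
   \sum_{t\in\vG}(f^**f)(st)
   \,=\, \langle Qf,Q(f_s)\rangle_{L^2(G/\vG)} .
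\end{equation}

\begin{prop}\label{prop:lattice}
  The group\/ $\vG$ is a lattice in\/ $G$.
\end{prop}

\begin{proof}
  Let $\delta>0$ and $q=|v|$. By Lemma~\ref{lem:proper}, there is a
  finite set $F\subseteq G$ with
\[
   |\langle\lambda v,v\rangle|^2 \,\leqslant\,
   \|v\|^4\,1_{F\vG}(\lambda)+\delta\,\langle\lambda q,q\rangle
   \qquad\text{for all }\lambda\in G .
\]
  So, Lemma~\ref{lem:Wiener} together with \eqref{eq:atoms} and
  \eqref{eq:unfold} shows that, for all $f\in\cP$,
\[
   \|v\|^4 \,\leqslant\, D\,\|v\|^4\sum_{s\in F}
   \langle Qf,Q(f_s)\rangle+D\,\delta\,\|S_qf\|^2 .
\]
  Suppose that $G/\vG$ has infinite volume. Then $L^2(G/\vG)$ has no
  non-zero invariant vector. The maps $f\mapsto Q(f_s)$ commute with
  left translation, so Fact~\ref{fact:mean} provides a sequence in
  $\cP$ along which the sum tends to $0$, while $S_qf$ tends to
  $\int q\dd\sigma$. Hence
  $\|v\|^4\leqslant D\,\delta\,\bigl(\int q\dd\sigma\bigr)^2$, which is
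  false for small $\delta$.
\end{proof}

It remains to read off the structure of the individual measures
$\mu_x$.

\begin{theorem}\label{thm:main}
  Let\/ $G$ be a second countable, locally compact, unimodular group,
  and let\/ $\mu$ be an ergodic random measure on\/ $G$ with sparse
  support\/ $\vL$ and sparse diffraction\/ $\pi$. Then there are
  lattices\/ $\vG_1,\dots,\vG_N$ in\/ $G$, where
\[
   1 \,\leqslant\, N \,\leqslant\, \dens(\vL)\dens(\pi),
\]
  finite-dimensional unitary representations\/ $\tau_j$ of\/ $\vG_j$,
  vectors\/ $\xi_j$ and integers\/ $k_j$ such that
\[
   \mu_x \,=\, \sum_{j=1}^N\,\sum_{i=1}^{k_j}\,\sum_{t\in\vG_j}
   \langle\tau_j(t)\xi_j,\eta_{ij}\rangle\,\delta_{g_{ij}t}
\]
  holds for almost every\/ $x$. Only the elements\/ $g_{ij}\in G$ and
  the vectors\/ $\eta_{ij}$ depend on\/ $x$. Moreover, $\pi$ is
  equivalent to a subrepresentation of\/
  $\bigoplus_{j=1}^N\Ind_{\vG_j}^G\tau_j$.
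\end{theorem}

\begin{proof}
  Consider one piece $v=1_{Y_j}w$ from \eqref{eq:split}, with its space
  $W$ and its lattice $\vG$. Let $\tau$ be the representation of $\vG$
  on $W$. By fixing Borel representatives of an orthonormal basis, we
  view $W$ as a space of functions on $X$. Define $\eta(y)\in W$ by
  $z(y)=\langle z,\eta(y)\rangle$ for all $z\in W$. As $\vG$ is
  countable, the relations
\[
   1_{Y_j}(y)\,w(y)=\langle v,\eta(y)\rangle
   \quad\text{and}\quad
   \eta(t^{-1}y)=\tau(t)^{-1}\eta(y)\quad\text{for all } t\in\vG
\]
  hold for all $y$ outside a $\sigma$-null set. For almost every $x$,
  they thus hold at \emph{all} points $y=g^{-1}x$. For such $x$, the
  restriction of $\mu_x$ to $\vL_x(Y_j)$ has the mass
  $\langle\tau(t)v,\eta(g^{-1}x)\rangle$ at $gt$, for all $g\in G$ and
  $t\in\vG$. So, it is a comb of type $(\vG,\tau)$ on each left coset
  of $\vG$.

  The set $E_0=\{\eta\ne0\}$ has finite measure. For almost every $x$,
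  the set $\vL_x(E_0)$ is a union of left cosets of $\vG$, say $k(x)$
  of them, and no other coset contributes. If $B$ is a Borel set of
  representatives for $G/\vG$, then
\begin{equation}\label{eq:count}
   \int_X k\dd m \,=\int_X\card(\vL_x(E_0)\cap B)\dd m(x)
   \,=\, \sigma(E_0)\vol(G/\vG) \,<\, \infty .
\end{equation}
  By ergodicity, $k$ is almost surely a finite constant. Summing over
  $j$ gives the formula for $\mu_x$.

  For $s$ in the space of $\Ind_\vG^G\tau$, put
  $\Psi s(x)=\sum_{g\vG\in G/\vG}\langle s(g),\eta(g^{-1}x)\rangle$.
  Almost surely, the terms do not depend on the representatives, and at
  most $k$ of them are non-zero. By \eqref{eq:Campbell},
\[
   \|\Psi s\|^2 \,\leqslant\, k\int_B\int_{E_0}
   |\langle s(g),\eta(y)\rangle|^2\dd\sigma(y)\dd g \,=\, k\,\|s\|^2 .
\]
  So, $\Psi$ is a bounded intertwiner into $L^2(m)$. It maps
  $s(g)=\sum_{t\in\vG}f(gt)\,\tau(t)v$ to $S_vf$. Hence $\cH$ lies in
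  the closure of the range of the sum of these $N$ intertwiners, and
  the last claim follows by polar decomposition.
\end{proof}

In particular, a group without lattices carries no doubly sparse
ergodic random measure. The theorem also contains a counterpart of the
support inequality of Donoho and Stark \cite{DS}, with the expected
extremal case.

\begin{coro}
  Every doubly sparse ergodic random measure satisfies\/
  $\dens(\vL)\dens(\pi)\geqslant1$. If equality holds, there is a
  lattice\/ $\vG$ with a unitary character\/ $\chi$ such that\/ $\mu_x$
  is almost surely a single comb of type\/ $(\vG,\chi)$.
\end{coro}

\begin{proof}
  Assume equality. The positive operator $1_YP\,1_Y$ fixes $w$ and has
  Hilbert--Schmidt norm at most $1$, so it is the projection to
  $\CC w$. Then $w$ is indecomposable, and $1_Ygw\in\CC w$ for all $g$.
  As $\sigma(gY)=\sigma(Y)$, each $gw$ either vanishes on $Y$ or is a
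  multiple of $w$. Thus $W=\CC w$, and
  $|\langle\lambda w,w\rangle|=\|w\|^2\,1_\vG(\lambda)$. Now,
  Lemma~\ref{lem:Wiener} and \eqref{eq:unfold} give
  $1\leqslant D\,\|Qf\|^2$ for all $f\in\cP$, whence
  $\vol(G/\vG)\leqslant D$ by Fact~\ref{fact:mean}. So,
  $k\leqslant1$ by \eqref{eq:count}.
\end{proof}

For point sets, we obtain an equivalence.

\begin{theorem}\label{thm:sets}
  For an ergodic point process, the following properties are
  equivalent.
\begin{enumerate}
\item The diffraction is discrete and sparse.
\item There are a Borel partition\/ $Y=Y_1\cup\dots\cup Y_N$ and
  cocompact lattices\/ $\vG_j$ such that, almost surely, each\/
  $\vL_x(Y_j)$ is a finite union of left cosets of\/ $\vG_j$.
\end{enumerate}
\end{theorem}

\begin{proof}
  Assume (2). The last part of the proof of Theorem~\ref{thm:main},
  with $W=\CC1_{Y_j}$, embeds $\pi$ into $\bigoplus_jL^2(G/\vG_j)$. So,
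  (1) follows from Example~\ref{ex:induced}.

  Assume (1), and consider a piece $v=1_{Y_j}$ from \eqref{eq:split}.
  The space $W$ is spanned by finitely many indicator functions, so it
  contains only finitely many indicator functions. Hence the stabiliser
  $\vG_j$ of $v$ has finite index in that of $W$, and is a lattice. As
  in \eqref{eq:count}, the set $\vL_x(Y_j)$ almost surely consists of
  finitely many of its left cosets.

  It remains to prove cocompactness. Fix $f\in\cP$, with support $K$,
  and $0\leqslant h\in\Cc(G)$ with $h*f\geqslant f$. The functions
  $F_g=S_w(f_g)$ are non-negative, have integral $\dens(\vL)$, and
  satisfy $\pi(h)F_g\geqslant F_g$. If $\|F_{g_n}\|\to\infty$ for some
  sequence, the unit vectors $F_{g_n}/\|F_{g_n}\|$ tend to $0$ in
  $L^1(m)$, hence weakly in $L^2(m)$. Their images under $\pi(h)$ have
  norm at least $1$, which contradicts compactness. So, $\|F_g\|$ is
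  bounded. On the other hand, with $Q$ the periodisation over $\vG_j$,
\[
   \|F_g\|^2 \,\geqslant\int_X\,\sum_{z\vG_j\subseteq\vL_x(Y_j)}
   \!\!Q(f_g)(z\vG_j)^2\dd m(x)
   \,=\, \sigma(Y_j)\,\|Q(f_g)\|^2
   \,\geqslant\, \frac{\sigma(Y_j)}{\vol(Kg\vG_j/\vG_j)} .
\]
  Thus, the volumes of the sets $Kp$ with $p\in G/\vG_j$ are bounded
  below. A maximal disjoint family of them is then finite, and the
  corresponding compact sets $K^{-1}Kp$ cover $G/\vG_j$.
\end{proof}

\begin{remark}\label{rem:every}
  For fixed cocompact lattices $\vG_1,\dots,\vG_r$, the measures
  $\sum_i\delta_{g_i\vG_i}$ form a vaguely compact set, as a continuous
  image of $\prod_iG/\vG_i$. So, in Theorem~\ref{thm:sets},
  \emph{every} measure in the support of the law of $\mu$ has this
  form. If $X$ is the hull of a Delone set and is minimal, this applies
  to the Delone set itself. \exend
\end{remark}

\section{Positive definite measures}\label{sec:posdef}

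We now turn to a single measure, with no invariant probability measure
at our disposal. Let $\gamma=\sum_{\lambda\in\vL}a(\lambda)\,
\delta_\lambda$ be \emph{positive definite}, so
$\gamma(f^**f)\geqslant0$ for all $f\in\Cc(G)$, where
$\vL=\{a\ne0\}$. The form $\langle f,h\rangle_\gamma=\gamma(h^**f)$
defines a Hilbert space, on which left translation gives a continuous
unitary representation $\pi_\gamma$. For $\gamma=\delta_\vG$, this is
$L^2(G/\vG)$. For Abelian $G$, the representation $\pi_\gamma$ is
discrete precisely when $\widehat{\gamma}$ has locally finite support.

Call $\vL$ \emph{bi-uniformly discrete} if there is a neighbourhood $U$
of $e$ such that each set $xUy$ with $x,y\in G$ contains at most one
point of $\vL$. Cocompact lattices have this property. For Abelian $G$,
it is the same as uniform discreteness.

\begin{theorem}\label{thm:posdef}
  Let\/ $\gamma\ne0$ be a positive definite measure on\/ $G$ with
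  bi-uniformly discrete support. If\/ $\pi_\gamma$ is discrete, there
  is a cocompact lattice\/ $\vG$ with a finite-dimensional unitary
  representation\/ $\tau$ such that\/ $\gamma$ is a finite sum of combs
  of type\/ $(\vG,\tau)$.
\end{theorem}

\begin{proof}
  For $\varphi,\psi\in\Cc(G)$ and $x,y\in G$, Eq.~\eqref{eq:conv} gives
\begin{equation}\label{eq:gram}
   \langle\varphi_y,\psi_x\rangle_\gamma \,=\,
   \sum_{\lambda\in\vL}a(\lambda)\,(\psi^**\varphi)(x\lambda y^{-1}).
\end{equation}
  For fixed $x,y$ and $\varphi=\psi$ of small support, this equals
  $a(x^{-1}y)\|\varphi\|_2^2$. Hence $a$ is a positive definite
  function on the abstract group $G$. After scaling,
  $a(g)=\langle g\xi,\xi\rangle$ for a unit vector $\xi$ in a unitary
  representation, which need not be continuous. Put
  $G_\varepsilon=\{g:\|g\xi-\xi\|<\varepsilon\}$, and let
  $W_\varepsilon$ be the span of $G_\varepsilon\xi$. Note that
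  $G_1\subseteq\vL$.

  Take $U$ as in the definition, and compact. Let $U_0$ be a
  neighbourhood of $e$ with $U_0^{-1}U_0\subseteq U$. Choose
  non-negative $f,\varphi\in\Cc(G)$ such that $\varphi$ and
  $\psi=f*\varphi$ are supported in $U_0$, with $\|\psi\|_2=1$. Then
  $\pi_\gamma(f)\varphi_y=\psi_y$ for all $y$. For functions supported
  in $U_0$, the sum \eqref{eq:gram} has at most one non-zero term,
  coming from $\vL\cap x^{-1}Uy$. Consequently,
\begin{equation}\label{eq:exact}
   \langle\varphi_y,\varphi_x\rangle_\gamma
   =\|\varphi\|_2^2\,\langle y\xi,x\xi\rangle
   \quad\text{and}\quad
   \langle\psi_y,\psi_x\rangle_\gamma=\langle y\xi,x\xi\rangle
   \qquad\text{if } x^{-1}y\in\vL .
\end{equation}

  This applies to all $x,y\in G_{1/2}$. So, $y\xi\mapsto\varphi_y$
  extends to a bounded linear map on $W_{1/2}$, whose composition with
  the compact operator $\pi_\gamma(f)$ is an isometry. Hence $W_{1/2}$
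  has finite dimension. As in Lemma~\ref{lem:AB}, the spaces
  $W_\varepsilon$ stabilise at some $W$, and $\vG=\{g:gW=W\}$ contains
  $G_\varepsilon$ for some $0<\varepsilon<1$. The orbit $\vG\xi$ is
  totally bounded, so $\vG$ is covered by finitely many left translates
  of $G_1\subseteq\vL$. Therefore, $\vG$ is discrete.

  By \eqref{eq:exact} with $x=y$, the vectors $\varphi_y$ with $y\in G$
  are bounded, so the unit vectors $\psi_y$ form a totally bounded set.
  There is thus a finite set $F\subseteq G$ such that each $x\in G$
  satisfies $\|\psi_x-\psi_y\|_\gamma<\varepsilon$ for some $y\in F$.
  By \eqref{eq:gram}, we then have
\[
   1-\tfrac12\varepsilon^2 \,<\,
   \mathrm{Re}\,\langle\psi_y,\psi_x\rangle_\gamma
   \,=\, c\;\mathrm{Re}\,a(\lambda)
\]
  for some $\lambda\in x^{-1}Uy$ and some $c\in[0,1]$. This means that
  $\lambda\in G_\varepsilon\subseteq\vG$, and $x\in Uy\vG$. So,
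  $G=C\vG$ with the compact set $C=UF$.

  Finally, choose a finite set $F'\subseteq\vG$ such that $F'\xi$ spans
  $W$. If $a$ does not vanish identically on $g\vG$, where $g\in C$,
  then it is non-zero somewhere on $gF'$. Every coset that meets $\vL$
  therefore meets the finite set $\vL\cap CF'$. On each coset, we have
  $a(gt)=\langle\tau(t)\xi,\eta\rangle$, where $\tau$ is the
  representation of $\vG$ on $W$, and $\eta$ is the projection of
  $g^{-1}\xi$ to $W$.
\end{proof}

\section{Specific results for Lie groups}\label{sec:Lie}

Let $G$ be a unimodular Lie group of dimension $n\geqslant1$, and fix a
basis $Z_1,\dots,Z_n$ of its Lie algebra. In any continuous unitary
representation $\pi$, the Laplacian
$\Delta=-\sum_i\mathrm{d}\pi(Z_i)^2$ is essentially self-adjoint on the
smooth vectors \cite{NS}. Let $N_\pi(T)$ be the rank of its spectral
projection for $[0,T^2]$. For $G=\RR^d$ and the diffraction of $\mu$,
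this counts the points of the support of the diffraction measure in a
ball of radius proportional to $T$.

\begin{lemma}\label{lem:Weyl}
  If\/ $N_\pi(T)=O(T^n)$ as\/ $T\to\infty$, then\/ $\pi$ is discrete
  and sparse.
\end{lemma}

\begin{proof}
  Let $\varphi\geqslant0$ be a smooth, even bump function on the Lie
  algebra. For small $\varepsilon$, define $\varphi_\varepsilon$ near
  $e$ by $\varphi_\varepsilon(\exp Z)=\varphi(Z/\varepsilon)$, and put
  $u_\varepsilon=\varphi_\varepsilon*\varphi_\varepsilon$. We have
  $\mathrm{d}\pi(Z)\pi(f)=\pi(\tilde Zf)$ for a right-invariant vector
  field $\tilde Z$. So, both $\pi(\varphi_\varepsilon)$ and
  $(1+\varepsilon^2\Delta)^n\pi(\varphi_\varepsilon)$ have norm
  $O(\varepsilon^n)$. The assumption gives
  $\|(1+\varepsilon^2\Delta)^{-n}\|_{\HS}^2=O(\varepsilon^{-n})$,
  whence $\|\pi(u_\varepsilon)\|_{\HS}^2=O(\varepsilon^{3n})$. On the
  other hand,
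\[
   \|u_\varepsilon\|_2^2 \,\geqslant\,
   \|u_\varepsilon\|_1^2\big/\vol(\supp u_\varepsilon)
   \,\geqslant\, c\,\varepsilon^{3n}
\]
  for some $c>0$, so $\pi$ is sparse. After normalisation, the
  $u_\varepsilon$ form an approximate identity. Thus, each $\pi(f)$ is
  a norm limit of compact operators.
\end{proof}

\begin{theorem}\label{thm:Lie}
  Let\/ $\pi$ be the diffraction of an ergodic point process on a
  unimodular Lie group of dimension\/ $n$. Then\/ $N_\pi(T)=O(T^n)$
  holds if and only if the process is a finite disjoint union of cosets
  of cocompact lattices, in the sense of
  Theorem~\textnormal{\ref{thm:sets}(2)}.
\end{theorem}

\begin{proof}
  One direction follows from Lemma~\ref{lem:Weyl} and
  Theorem~\ref{thm:sets}. For the other, $\pi$ embeds into
  $\bigoplus_jL^2(G/\vG_j)$. On each summand, $\Delta$ is an elliptic
  operator of order two on a compact manifold of dimension $n$, and
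  Weyl's law applies.
\end{proof}

In a connected simple Lie group with trivial centre and real rank at
least two, every lattice is arithmetic \cite[Ch.~IX]{Mar}. A connected,
simply connected nilpotent Lie group has a lattice if and only if its
Lie algebra has a basis with rational structure constants, and all its
lattices are cocompact \cite[Ch.~II]{Rag}. Together with
Theorems~\ref{thm:main} and \ref{thm:sets}, this gives the following.

\begin{coro}
  On a connected simple Lie group with trivial centre and real rank at
  least two, a doubly sparse ergodic random measure is almost surely
  supported on finitely many cosets of arithmetic subgroups. A
  connected, simply connected nilpotent Lie group carries a doubly
  sparse ergodic random measure if and only if its Lie algebra is
  defined over the rationals. \qed
\end{coro}

\begin{remark}
  The exponent $n$ in Theorem~\ref{thm:Lie} cannot be replaced by
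  $n+1$. In \cite{KS}, there is a Delone set in $\RR$ that contains no
  infinite arithmetic progression, while the Fourier transform of its
  Dirac comb is a pure point measure with $O(T^2)$ atoms in $[-T,T]$.
  The comb is almost periodic, so its hull is minimal. By
  Remark~\ref{rem:every}, the resulting process, and its product with a
  random translate of $\ZZ^{n-1}$, are not unions of finitely many
  lattice cosets.

  We do not know whether discreteness alone forces the lattice
  structure on a non-compact simple Lie group. Our hypothesis also
  concerns the full representation $\pi$. The analogous question for
  point sets in a symmetric space, with a bound on the spherical
  diffraction only, is not answered here. \exend
\end{remark}

\end{document}
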